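\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\usepackage[top=25mm, bottom=30mm, left=30mm, right=30mm]{geometry}
\newtheorem{Def}{\bf Definition}[subsection]
\newtheorem{Thm}[Def]{\bf Theorem}
\newtheorem{Lem}[Def]{\bf Lemma}
\newtheorem{Pro}[Def]{\bf Proposition}
\newtheorem{ThmA}{\bf Theorem}
\renewcommand{\theThmA}{\Alph{ThmA}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\ess}{\mathrm{ess}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}

\title{\bf Factors with condition (AO) which have\\ many Cartan subalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Isono proved that a $\rm II_1$ factor with the $\rm W^*CBAP$ and condition $\rm (AO)^+$ is strongly solid. We show that this fails for Ozawa's original condition (AO). We construct non-injective $\rm II_1$ factors with condition (AO), Cowling--Haagerup constant one and the Haagerup property which have Cartan subalgebras. Some of them come from profinite actions of free groups. Another has continuum many Cartan subalgebras, even up to conjugacy by automorphisms. We also show that condition (AO) does not imply relative solidity of the tensor square. The constructions are based on strong convergence of random permutations.
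\end{abstract}

\section{\bf Introduction}

Akemann and Ostrand \cite{AO75} discovered that the left and right regular representations of a free group generate a minimal tensor product modulo the compact operators. Ozawa turned this into a condition on von Neumann algebras \cite{Oz04}. A von Neumann algebra $M\subset\B(H)$ satisfies \textit{condition} (AO) if there are $\sigma$-weakly dense unital $C^*$-subalgebras $\mathcal A\subset M$ and $\mathcal B\subset M'$, with $\mathcal A$ locally reflexive, such that
\[
\nu\colon \mathcal A\odot\mathcal B\longrightarrow \B(H)/\K(H);\quad a\otimes b\longmapsto ab+\K(H)
\]
is bounded for the minimal tensor norm. He proved that a finite von Neumann algebra with this condition is \textit{solid}, meaning that every diffuse subalgebra has injective relative commutant.

The corresponding property for normalizers is due to Ozawa and Popa \cite{OP10}. A finite von Neumann algebra $M$ is \textit{strongly solid} if $\mathcal N_M(A)''$ is injective for every diffuse injective $A\subset M$. A non-injective strongly solid factor has no \textit{Cartan subalgebra}, that is, no maximal abelian subalgebra whose normalizer generates the factor. Strong solidity was established for free group factors in \cite{OP10}, and for factors of weakly amenable bi-exact groups in \cite{CS13,CSU13}; see also \cite{PV14}. One cannot simply omit weak amenability, since $\mathbb Z^2\rtimes \mathrm{SL}(2,\mathbb Z)$ is bi-exact \cite{Oz09} and its factor has a Cartan subalgebra.

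Isono \cite{Is15} found a version of these theorems in which no group appears. For $M$ in standard form, his \textit{condition} $\rm (AO)^+$ asks that (AO) holds with $\mathcal B=J\mathcal AJ$ and that $\nu$ has a u.c.p.\ lift $\mathcal A\otimes_{\min}J\mathcal AJ\to\B(H)$.

\bigskip
\noindent
{\bf Theorem} (\cite[Theorem A]{Is15}). \textit{A $\rm II_1$ factor with separable predual, condition $\rm (AO)^+$ and the $W^*$CBAP is strongly solid.}
\bigskip

The lift is used in an essential way in the proof, and it is pointed out in \cite{Is15} that condition (AO) does not suffice for the argument. Later developments also work with strengthened forms of the condition, such as the strong condition (AO) of Houdayer and Isono \cite{HI17} and the biexactness of Ding and Peterson \cite{DP23}. It is natural to ask whether this is only a matter of technique. Does Ozawa's condition, together with the $\rm W^*CBAP$, already exclude Cartan subalgebras? Solid algebras which are not biexact were constructed in \cite{DP23} and, among group algebras, in \cite{Sol26}. As far as we know, the question above has remained open.

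In this paper we answer it in the negative. The first counterexamples are group measure space factors.

\begin{ThmA}\label{A}
For every integer $r\geq2$ there is a free ergodic profinite probability measure preserving action $\F_r\curvearrowright X$ such that the non-injective $\rm II_1$ factor $L^\infty(X)\rtimes\F_r$ satisfies condition $\rm (AO)$, has the $W^*$CBAP with constant one, and has the Haagerup property. For each $r$, such actions give continuum many pairwise non-isomorphic factors.
\end{ThmA}

These factors have a unique Cartan subalgebra up to unitary conjugacy by \cite{OP10}. One might therefore hope that (AO) and the $\rm W^*CBAP$ still imply uniqueness. Our main theorem shows that they do not even imply countability.

\begin{ThmA}\label{B}
There is a non-injective $\rm II_1$ factor $M$ with separable predual which satisfies condition $\rm (AO)$, has the $W^*$CBAP with constant one, has the Haagerup property, and contains Cartan subalgebras $A_S$ $(S\subset\N)$ with the following properties.
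\begin{itemize}
\item[$(1)$] $A_S$ and $A_T$ are unitarily conjugate if and only if $S\triangle T$ is finite.
\item[$(2)$] For each $S$, there are only countably many $T$ such that $A_S$ and $A_T$ are conjugate by an automorphism of $M$.
\end{itemize}
In particular, $M$ is solid and has continuum many Cartan subalgebras up to automorphisms.
\end{ThmA}

Factors with non-conjugate Cartan subalgebras go back to Connes and Jones \cite{CJ82}. Further examples were given by Ozawa and Popa \cite{OP10b}, and Speelman and Vaes \cite{SV12} produced factors with uncountably many. The point of Theorem \ref{B} is that this behavior is compatible with every hypothesis of Isono's theorem except the lift.

Strengthened forms of (AO) are also used in prime factorization results \cite{OP04,HI17}. Their main step is \textit{relative solidity} of tensor products: if $N_1,N_2$ are factors of bi-exact groups and $Q\subset N_1\ovt N_2$ has non-injective relative commutant, then $Q$ intertwines into $N_1\otimes1$ or $1\otimes N_2$ in the sense of Popa (see \cite[Chapter 15]{BO}). This also fails under condition (AO).

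\begin{ThmA}\label{C}
There is a non-injective $\rm II_1$ factor $N$ with separable predual which satisfies condition $\rm (AO)$, has the $W^*$CBAP with constant one, has the Haagerup property, and has the following properties.
\begin{itemize}
\item[$(1)$] $N$ contains an irreducible regular hyperfinite $\rm II_1$ subfactor.
\item[$(2)$] There is an abelian subalgebra $Q\subset N\ovt N$ such that $Q\not\preceq N\otimes1$ and $Q\not\preceq 1\otimes N$, while $Q'\cap(N\ovt N)$ is amenable relative to neither $N\otimes1$ nor $1\otimes N$.
\end{itemize}
\end{ThmA}

None of these factors is strongly solid, so Isono's theorem gives the following consequence.

\bigskip
\noindent
{\bf Corollary.} \textit{The factors in Theorems \ref{A}, \ref{B} and \ref{C} satisfy condition $\rm (AO)$, but do not satisfy condition $\rm (AO)^+$ for any choice of the dense $C^*$-subalgebra.}
\bigskip

All our examples are crossed products $B\rtimes\F_r$, where $B$ is the weak closure of an increasing union of finite dimensional invariant subalgebras. The approximation properties are then automatic. In Section \ref{crit} we show that condition (AO) for such a crossed product follows from a property of the unitary representation on $L^2(B)$ alone, namely that it is tempered modulo compact operators. In Section \ref{cartan} we obtain such representations from the strong convergence theorems for random permutations of Bordenave and Collins \cite{BC19} and of Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV}. Since the criterion does not involve the multiplication of $B$, we can twist the multiplication so as to create many Cartan subalgebras.

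Several ideas are borrowed from earlier work. Haagerup and Thorbj{\o}rnsen \cite{HT05} used a direct sum of strongly convergent representations to produce an extension of $C^*_\lambda(\F_2)$ with no completely positive lift, and our construction transplants this mechanism to the standard form of a factor. Norms of Koopman operators modulo finite rank operators occur in the restricted spectral gap theorem of \cite{BIS17}. Countability of conjugacy classes is proved by a separability argument in the style of \cite{Co80,Oz04b}. In place of property (T), we use a spectral gap for tensor products of the finite dimensional representations in the construction.

Our examples are of type $\rm II_1$ and are not constructed as group algebras. We do not settle the following cases.

\bigskip
\noindent
{\bf Problem.} \textit{Can a non-injective factor with condition $\rm (AO)$ and the $W^*$CBAP have a Cartan subalgebra if it is a group factor, or if it is of type $\rm III$?}

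\section{\bf Preliminaries}

For $C^*$-algebras, $\otimes$ denotes the minimal tensor product. We write $\mathcal Q(H):=\B(H)/\K(H)$, and $\|T\|_\ess$ for the norm of the image of $T\in\B(H)$ in $\mathcal Q(H)$. Unitary representations of a discrete group $\Gamma$ are extended linearly to $\C[\Gamma]$. The left and right regular representations are denoted by $\lambda$ and $\rho$. We put $\N=\{1,2,\dots\}$ and $[m]=\{1,\dots,m\}$.

\subsection{\bf Bi-exact groups and crossed products}\label{cp}

By \cite[Lemma 15.1.4]{BO}, a countable group $\Gamma$ is bi-exact if and only if it is exact and there is a u.c.p.\ map
\begin{equation}\label{lift}
\Theta\colon C^*_\lambda(\Gamma)\otimes C^*_\rho(\Gamma)\to\B(\ell^2(\Gamma))
\quad\text{with}\quad
\Theta(\lambda_g\otimes\rho_h)-\lambda_g\rho_h\in\K(\ell^2(\Gamma))
\end{equation}
for all $g,h\in\Gamma$. Free groups are bi-exact.

Let $\alpha$ be a trace preserving action of $\Gamma$ on a tracial von Neumann algebra $(B,\tau)$. We use the same letter $\alpha$ for the \textit{Koopman representation} on $L^2(B)$. Put $M=B\rtimes\Gamma$, with canonical unitaries $u_g$. Under the identification $L^2(M)=L^2(B)\otimes\ell^2(\Gamma)$ given by $bu_k\mapsto b\otimes\delta_k$, we have
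\begin{equation}\label{lr}
u_gJu_hJ=\alpha_g\otimes\lambda_g\rho_h\qquad(g,h\in\Gamma).
\end{equation}

\begin{Def}\upshape
The action is \textit{locally finite dimensional} if there is an increasing sequence $(B_n)_n$ of finite dimensional $\Gamma$-invariant unital $*$-subalgebras whose union is $\sigma$-weakly dense in $B$.
\end{Def}

For abelian $B$, this says that the action is profinite. Given such a sequence, we put
\begin{equation}\label{dense}
\mathcal A_n:=C^*(B_n,\ u_g\ (g\in\Gamma))=B_n\rtimes_r\Gamma,
\qquad
\mathcal A:=\overline{\textstyle\bigcup_n\mathcal A_n}^{\,\|\cdot\|}\subset M.
\end{equation}
Then $\mathcal A$ is $\sigma$-weakly dense in $M$, and it is the reduced crossed product of an AF algebra by $\Gamma$. If $\Gamma$ is exact, then $\mathcal A$ is exact and hence locally reflexive \cite[Chapters 9 and 10]{BO}.

\subsection{\bf Approximation properties}

A von Neumann algebra has the $\rm W^*CBAP$ \textit{with constant one} if its identity map is a point $\sigma$-weak limit of normal finite rank maps whose c.b.\ norms have limit superior at most $1$. A tracial von Neumann algebra has the \textit{Haagerup property} if its identity map is a point $\|\cdot\|_2$ limit of normal trace preserving u.c.p.\ maps which are compact on $L^2$. The next lemma is well known.

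\begin{Lem}\label{approx}
The crossed product $M=B\rtimes\F_r$ by a locally finite dimensional action has the $W^*$CBAP with constant one and the Haagerup property.
\end{Lem}
\begin{proof}
Let $E_n\colon M\to B_n\rtimes\F_r$ be the trace preserving conditional expectation. A Herz--Schur multiplier $\varphi$ on $\F_r$ defines a normal map $m_\varphi(bu_g)=\varphi(g)bu_g$ on $M$ with $\|m_\varphi\|_{\rm c.b.}\leq\|\varphi\|_{\rm c.b.}$, as one sees from the embedding $bu_g\mapsto bu_g\otimes\lambda_g$. There are finitely supported $\varphi_n$ converging pointwise to $1$ with $\|\varphi_n\|_{\rm c.b.}\to1$ \cite[Section 12.3]{BO}. The maps $m_{\varphi_n}\circ E_n$ have finite rank and converge to the identity pointwise in $\|\cdot\|_2$. Being uniformly bounded, they also converge in the point $\sigma$-weak topology. For the Haagerup property, use instead the positive definite functions $\varphi_n(g)=e^{-|g|/n}$ \cite{Ha79}.
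\end{proof}

\subsection{\bf Intertwining and relative amenability}\label{int}

Let $P,Q$ be unital subalgebras of a tracial von Neumann algebra $M$ with separable predual. By Popa's theorem \cite{Po06}, $Q\not\preceq P$ if and only if there are unitaries $w_n\in Q$ with $\|E_P(aw_nb)\|_2\to0$ for all $a,b\in M$. It suffices to check this for $a,b$ in a set spanning a $\sigma$-weakly dense $*$-subalgebra. In this case $Q$ is not unitarily conjugate to a subalgebra of $P$.

Following \cite{OP10}, $Q$ is \textit{amenable relative to} $P$ if the basic construction $\langle M,e_P\rangle$ has a $Q$-central state which extends the trace of $M$.

\subsection{\bf Strong convergence of random permutations}

Let the symmetric group $\Sym_m$ act diagonally on $[m]^4$. We denote by $W_m$ its representation on the orthogonal complement of the invariant vectors in $\ell^2([m]^4)$.

\begin{Thm}[\cite{CGTV}; see also \cite{Ca24}]\label{strong}
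Let $r\geq2$, $f\in\C[\F_r]$ and $\varepsilon>0$. If $\sigma\colon\F_r\to\Sym_m$ is a uniformly random homomorphism, then
\[
\lim_{m\to\infty}\mathbb P\big(\|(W_m\circ\sigma)(f)\|>\|\lambda(f)\|+\varepsilon\big)=0.
\]
\end{Thm}

This is the theorem on stable representations in \cite{CGTV}. Indeed, the irreducible components of $W_m$ are given by Young diagrams with between one and four boxes outside the first row, and these form finitely many non-trivial stable sequences. The same statement for $[m]$ and $[m]^2$ in place of $[m]^4$ was proved earlier in \cite{BC19}. The fourth power is needed only for part (2) of Theorem \ref{B}.

\section{\bf Condition (AO) for Crossed Products}\label{crit}

\subsection{\bf Essentially tempered representations}

\begin{Def}\upshape
A unitary representation $\pi$ of a discrete group $\Gamma$ on a Hilbert space $L$ is \textit{essentially tempered} if $\|\pi(f)\|_\ess\leq\|\lambda(f)\|$ for all $f\in\C[\Gamma]$.
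\end{Def}

Equivalently, $\lambda_g\mapsto\pi_g+\K(L)$ defines a $*$-homomorphism $C^*_\lambda(\Gamma)\to\mathcal Q(L)$. We do not require it to have a lift.

\begin{Lem}\label{two}
Let $\Gamma$ be bi-exact and let $\pi$ be an essentially tempered representation of $\Gamma$ on $L$. Then the representation $\Pi(g,h):=\pi_g\otimes\lambda_g\rho_h$ of $\Gamma\times\Gamma$ on $L\otimes\ell^2(\Gamma)$ is essentially tempered.
\end{Lem}
\begin{proof}
Fix $f\in\C[\Gamma\times\Gamma]$ and $\varepsilon>0$, and let $c$ be the norm of $f$ in $C^*_\lambda(\Gamma\times\Gamma)$. With $\Theta$ as in \eqref{lift}, put $w_{g,h}=\lambda_g\rho_h$ and $t_{g,h}=\Theta(\lambda_g\otimes\rho_h)$.

Take a quasi-central approximate unit $(e_i)_i$ of $\K(\ell^2(\Gamma))\subset\B(\ell^2(\Gamma))$ consisting of finite rank positive contractions, and put $d_i=(1-e_i)^{1/2}$. The commutators of $e_i^{1/2}$ and of $d_i$ with $w_{g,h}$ tend to zero in norm. So does $d_i(w_{g,h}-t_{g,h})d_i$, since $w_{g,h}-t_{g,h}$ is compact. Hence
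\[
\|w_{g,h}-e_i^{1/2}w_{g,h}e_i^{1/2}-d_it_{g,h}d_i\|\to0\qquad(g,h\in\Gamma).
\]
Fix a large $i$, let $p$ be the support projection of $e_i$, and define an isometry
\[
V\colon\ell^2(\Gamma)\to p\ell^2(\Gamma)\oplus\ell^2(\Gamma);\quad\xi\mapsto(e_i^{1/2}\xi,\,d_i\xi).
\]
If $i$ is large enough, then
\begin{equation}\label{split}
\|\Pi(f)-(1\otimes V)^*(T_1\oplus T_2)(1\otimes V)\|<\varepsilon,
\end{equation}
where
\[
T_1=\sum_{g,h}f(g,h)\,\pi_g\otimes pw_{g,h}p,\qquad
T_2=\sum_{g,h}f(g,h)\,\pi_g\otimes t_{g,h}.
\]
Since $\Theta$ is completely contractive, Fell's absorption principle gives
\[
\|T_2\|\leq\Big\|\sum_{g,h}f(g,h)\,\pi_g\otimes\lambda_g\otimes\rho_h\Big\|=c.
\]
Since $p$ has finite rank, $\mathcal Q(L\otimes p\ell^2(\Gamma))=\mathcal Q(L)\otimes\B(p\ell^2(\Gamma))$. The $*$-homomorphism $C^*_\lambda(\Gamma)\to\mathcal Q(L)$ is completely contractive, so
\[
\|T_1\|_\ess\leq\Big\|\sum_{g,h}f(g,h)\,\lambda_g\otimes pw_{g,h}p\Big\|
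\leq\Big\|\sum_{g,h}f(g,h)\,\lambda_g\otimes\lambda_g\rho_h\Big\|=c.
\]
The last equality holds because the action $(g,h)\cdot(x,y)=(gx,gyh^{-1})$ of $\Gamma\times\Gamma$ on itself is free and transitive. Now \eqref{split} yields $\|\Pi(f)\|_\ess\leq c+\varepsilon$.
\end{proof}

To pass from the group to the crossed product, we use the fact that finite dimensional coefficients have no effect on temperedness.

\begin{Lem}\label{coef}
Let a discrete group $\Lambda$ act by $\beta$ on a finite dimensional $C^*$-algebra $C$, preserving a faithful trace. Let $(\phi,U)$ be a unital covariant representation on a Hilbert space $K$ such that $\|U(f)\|\leq\|\lambda(f)\|$ for all $f\in\C[\Lambda]$. Then $(\phi,U)$ defines a representation of $C\rtimes_r\Lambda$.
\end{Lem}
\begin{proof}
Let $C$ act on $L^2(C)$ by left multiplication. Consider the covariant representation on $L^2(C)\otimes K$ given by $c\mapsto c\otimes1$ and $g\mapsto\beta_g\otimes U_g$. For a finitely supported family $(c_g)_g$ in $C$, the assumption on $U$ implies
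\[
\Big\|\sum_gc_g\beta_g\otimes U_g\Big\|\leq\Big\|\sum_gc_g\beta_g\otimes\lambda_g\Big\|.
\]
By Fell's absorption principle, the right hand side is the norm of $\sum_gc_gg$ in $C\rtimes_r\Lambda$.

The map $L^2(C)\otimes K\ni c\otimes\xi\mapsto\phi(c)\xi\in K$ is bounded because $\dim C<\infty$. It is surjective, and it intertwines the covariant representation above with $(\phi,U)$. Its polar decomposition therefore identifies $(\phi,U)$ with a subrepresentation of the former.
\end{proof}

\subsection{\bf A criterion}

\begin{Thm}\label{criterion}
Let $\Gamma$ be a countably infinite bi-exact group with a locally finite dimensional action on $(B,\tau)$. Put $M=B\rtimes\Gamma$ and let $\mathcal A$ be as in \eqref{dense}. Then the following conditions are equivalent.
\begin{itemize}
\item[$(1)$] The Koopman representation on $L^2(B)$ is essentially tempered.
\item[$(2)$] The map $\nu\colon\mathcal A\odot J\mathcal AJ\to\mathcal Q(L^2(M))$ is min-bounded.
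\end{itemize}
If they hold, then $M\subset\B(L^2(M))$ satisfies condition $\rm (AO)$.
\end{Thm}
\begin{proof}
Assume (1). By \eqref{lr} and Lemma \ref{two}, the unitaries $U_{(g,h)}:=\nu(u_g\otimes Ju_hJ)$ define a $*$-homomorphism $C^*_\lambda(\Gamma\times\Gamma)\to\mathcal Q(L^2(M))$. For each $n$, the restriction of $\nu$ to the finite dimensional algebra $C:=B_n\otimes JB_nJ$ is covariant with respect to $U$ and the action $\Ad u_g\otimes\Ad(Ju_hJ)$. Represent $\mathcal Q(L^2(M))$ faithfully on a Hilbert space and apply Lemma \ref{coef}. Since
\[
C\rtimes_r(\Gamma\times\Gamma)=(B_n\rtimes_r\Gamma)\otimes(JB_nJ\rtimes_r\Gamma)=\mathcal A_n\otimes J\mathcal A_nJ,
\]
we find that $\nu$ is contractive for the minimal norm on $\mathcal A_n\odot J\mathcal A_nJ$. This holds for every $n$, so (2) follows by norm approximation.

Assume (2). Then $g\mapsto u_gJu_gJ$ is essentially tempered, since $\|\sum_g f(g)u_g\otimes Ju_gJ\|_{\min}=\|\lambda(f)\|$ for $f\in\C[\Gamma]$. Its restriction to the invariant subspace $L^2(B)$ is the Koopman representation, which gives (1).

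The last assertion holds because $\mathcal A$ is locally reflexive.
\end{proof}

\section{\bf Existence of Cartan subalgebras}\label{cartan}

From now on, $\Gamma=\F_r$ with $r\geq2$ and free generators $s_1,\dots,s_r$. Put
\[
\mu:=\frac1{2r}\sum_{i=1}^r(s_i+s_i^{-1})\in\C[\Gamma].
\]
Since $\Gamma$ is not amenable, we can fix $\kappa$ with $\|\lambda(\mu)\|<\kappa<1$.

\subsection{\bf A profinite group}

Fix a sequence $(f_i)_{i\geq1}$ in $\C[\Gamma]$ which is dense for the $\ell^1$-norm.

\begin{Lem}\label{tower}
There are integers $4\leq m_1<m_2<\cdots$ and homomorphisms $\sigma_j\colon\Gamma\to\Sym_{m_j}$ such that the representations
\[
U_j:=\ell^2([m_1]^4)\otimes\cdots\otimes\ell^2([m_{j-1}]^4)\otimes W_{m_j},
\]
on which $\Gamma$ acts through $(\sigma_1,\dots,\sigma_j)$, satisfy
\[
\|U_j(\mu)\|\leq\kappa,\qquad\|U_j(f_i)\|\leq\|\lambda(f_i)\|+1/j\quad(i\leq j).
\]
\end{Lem}
\begin{proof}
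By Theorem \ref{strong} and a diagonal argument, there are homomorphisms $\gamma_m\colon\Gamma\to\Sym_m$ such that $\pi_m:=W_m\circ\gamma_m$ satisfies $\limsup_m\|\pi_m(f)\|\leq\|\lambda(f)\|$ for every $f=f_i$, and hence for every $f\in\C[\Gamma]$. Thus $(\pi_m)_m$ defines a $*$-homomorphism
\[
C^*_\lambda(\Gamma)\longrightarrow\prod_m\B(W_m)\Big/\bigoplus_m\B(W_m).
\]
Tensoring it with a matrix algebra, we obtain for every finite dimensional unitary representation $\pi$ of $\Gamma$ that
\[
\limsup_m\|(\pi\otimes\pi_m)(f)\|\leq\|(\pi\otimes\lambda)(f)\|=\|\lambda(f)\|\qquad(f\in\C[\Gamma]).
\]
Suppose that $m_l$ and $\sigma_l$ have been chosen for $l<j$. Apply this inequality to the representation $\pi$ on $\bigotimes_{l<j}\ell^2([m_l]^4)$ and to $f=\mu,f_1,\dots,f_j$. Any large enough $m_j$ then works, with $\sigma_j=\gamma_{m_j}$.
\end{proof}

We fix these data and put
\[
G:=\prod_{j\in\N}\Sym_{m_j},\qquad\sigma:=(\sigma_j)_j\colon\Gamma\to G.
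\]
Representations and actions of $G$ are regarded as those of $\Gamma$ through $\sigma$. Every continuous irreducible representation of $G$ has the form $\bigotimes_j\chi_j$, where $\chi_j$ is an irreducible representation of $\Sym_{m_j}$ and is trivial for all but finitely many $j$. Its \textit{level} is the largest $j$ such that $\chi_j$ is non-trivial, and the trivial representation has level $0$. There are finitely many irreducible representations of each level.

We say that a continuous unitary representation of $G$ has \textit{degree at most $d$} if, for each of its irreducible components $\bigotimes_j\chi_j$, every $\chi_j$ is contained in $\ell^2([m_j]^d)$. Degree at most $d$ implies degree at most $d+1$. These bounds are preserved by complex conjugation and add under tensor products.

\begin{Lem}\label{reps}
\begin{itemize}
\item[$(1)$] If $\pi$ has degree at most $4$ and no non-zero $G$-invariant vector, then $\|\pi(\mu)\|\leq\kappa$.
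\item[$(2)$] If $\pi$ has degree at most $4$ and finite multiplicities, then it is essentially tempered as a representation of $\Gamma$.
\item[$(3)$] For each $j$, let $V_j$ be a non-zero subrepresentation of $W_{m_j}$. Then the normalized trace of $V_j(\sigma_j(g))$ tends to zero as $j\to\infty$, for every $g\in\Gamma\setminus\{e\}$.
\end{itemize}
\end{Lem}
\begin{proof}
An irreducible representation of degree at most $4$ and level $j\geq1$ is contained in $U_j$. This gives (1).

For (2), decompose $\pi=\bigoplus_{j\geq0}\pi^{(j)}$ according to the level. Each $\pi^{(j)}$ is finite dimensional, so
\[
\|\pi(f_i)\|_\ess\leq\limsup_j\|U_j(f_i)\|\leq\|\lambda(f_i)\|.
\]
By density, the same inequality holds on $\C[\Gamma]$.

For (3), note that $V_j$ is contained in $U_j$. Hence every pointwise limit point of the normalized characters of $V_j\circ\sigma_j$ extends to a tracial state on $C^*_\lambda(\Gamma)$. By Powers' theorem \cite{Pow75}, the canonical trace is the only one.
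\end{proof}

\subsection{\bf Actions of product type}

\begin{Def}\upshape
Let $(B,\tau)=\overline{\bigotimes}_{k\in\N}(D_k,\tau_k)$, where each $D_k$ is a finite dimensional $C^*$-algebra with a faithful tracial state $\tau_k$ and a continuous $\tau_k$-preserving action of $G$. We call the product action $\alpha$ of $G$ on $B$ \textit{admissible} if, as a representation of $G$,
\[
L^2(B)\simeq\bigotimes_{j\in\N}(H_j,\omega_j),
\]
where $H_j$ is a subrepresentation of the $\Sym_{m_j}$-representation $\ell^2([m_j]^2)$ whose invariant vectors are the multiples of a unit vector $\omega_j$.
\end{Def}

\begin{Pro}\label{main}
For an admissible action, we have $B^\Gamma=B^G=\C$. The crossed product $M=B\rtimes\Gamma$ is non-injective, satisfies condition $\rm (AO)$, and has the $W^*$CBAP with constant one and the Haagerup property.
\end{Pro}
\begin{proof}
The representation $L^2(B)$ has degree at most $2$. Its components of level at most $j$ lie in the finite dimensional space $H_1\otimes\cdots\otimes H_j$. So it has finite multiplicities, and its $G$-invariant vectors are the scalars. By Lemma \ref{reps}(1), there are no further $\Gamma$-invariant vectors. By Lemma \ref{reps}(2), the Koopman representation of $\Gamma$ is essentially tempered. The action is locally finite dimensional with $B_n=D_1\otimes\cdots\otimes D_n$, so Theorem \ref{criterion} and Lemma \ref{approx} apply. Finally, $M$ is not injective because it is finite and contains $L\Gamma$.
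\end{proof}

The next lemma will be used to distinguish factors and Cartan subalgebras. It says that a homomorphism which almost fixes the generators of $\Gamma$ cannot change the type of a finite dimensional representation in $B$. The bound does not depend on the representation. Put $\delta:=(1-\kappa)/2$.

\begin{Lem}\label{rigid}
Consider an admissible action on $B$ and put $M=B\rtimes\Gamma$. Let $C\subset B$ be a $G$-invariant von Neumann subalgebra. Let $V\subset B$ be a non-zero finite dimensional $G$-invariant subspace which has no irreducible component in common with $L^2(C)$. Let $P\subset M$ be a von Neumann subalgebra containing $V$ and $L\Gamma$, and let $\theta\colon P\to M$ be a unital trace preserving $*$-homomorphism with $\theta(V)\subset C\rtimes\Gamma$. Then
\[
\max_{1\leq i\leq r}\|\theta(u_{s_i})-u_{s_i}\|_2\geq\delta.
\]
\end{Lem}
\begin{proof}
Consider the representation $\pi_g:=\Ad u_g\otimes\overline{\alpha_g}$ of $\Gamma$ on
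\[
L^2(C\rtimes\Gamma)\otimes\overline V=\big(L^2(C)\otimes\overline V\big)\oplus\big(L^2(C)\otimes\ell^2(\Gamma\setminus\{e\})\otimes\overline V\big).
\]
The first summand is a representation of $G$ of degree at most $4$ with no non-zero invariant vector, so Lemma \ref{reps}(1) applies to it. In the second summand, $\Gamma$ acts on $\Gamma\setminus\{e\}$ by conjugation. The stabilizers are cyclic and hence amenable, so this summand is weakly contained in $\lambda$. Therefore $\|\pi(\mu)\|\leq\kappa$.

Let $v_1,\dots,v_d$ be an orthonormal basis of $V\subset L^2(B)$. The elements $\sum_lv_lv_l^*$ and $\sum_lv_l^*v_l$ do not depend on the basis, so they are $G$-invariant. Since $B^G=\C$, taking traces gives
\begin{equation}\label{frame}
\sum_lv_lv_l^*=\sum_lv_l^*v_l=d\cdot1.
\end{equation}
The unit vector
\[
\xi:=d^{-1/2}\sum_l\theta(v_l)\otimes\overline{v_l}\ \in\ L^2(C\rtimes\Gamma)\otimes\overline V
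\]
does not depend on the basis either. Fix $g\in\Gamma$ and put $u=u_g$ and $w=\theta(u_g)$. Expressing $\xi$ in the basis $(\alpha_g(v_l))_l$ and using $\theta(\alpha_g(v_l))=w\theta(v_l)w^*$, we get
\begin{align*}
\|\pi_g\xi-\xi\|&=\Big(\frac1d\sum_l\|u\theta(v_l)u^*-w\theta(v_l)w^*\|_2^2\Big)^{1/2}\\
&\leq\Big(\frac1d\sum_l\|(u-w)\theta(v_l)\|_2^2\Big)^{1/2}+\Big(\frac1d\sum_l\|\theta(v_l)(u-w)^*\|_2^2\Big)^{1/2}\\
&=2\|u-w\|_2,
\end{align*}
where the last equality comes from \eqref{frame}. Averaging over $g=s_i^{\pm1}$, we conclude that
\[
1-\kappa\leq\|\xi-\pi(\mu)\xi\|\leq2\max_i\|\theta(u_{s_i})-u_{s_i}\|_2.\qedhere
\]
\end{proof}

\subsection{\bf Proof of Theorem \ref{A}}

For an infinite subset $S\subset\N$, let $X_S:=\prod_{j\in S}[m_j]$ with the product of the uniform measures. The action of $G$ on $L^\infty(X_S)$ is admissible, with $H_j=\ell^2([m_j])$ for $j\in S$ and $H_j=\C$ otherwise. The action of $\Gamma$ is profinite, and it is ergodic by Proposition \ref{main}.

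Write $\ell^2_0([m]):=\ell^2([m])\ominus\C1$, and let $g\neq e$. By Lemma \ref{reps}(3) applied to $\ell^2_0([m_j])$, the proportion of points of $[m_j]$ fixed by $\sigma_j(g)$ tends to zero. The measure of the fixed point set of $g$ in $X_S$ is the product of these proportions over $j\in S$, so it is zero. Thus the action is free, and $M_S:=L^\infty(X_S)\rtimes\Gamma$ is a $\rm II_1$ factor with Cartan subalgebra $L^\infty(X_S)$. By Proposition \ref{main}, it has the properties in the first sentence of the theorem.

It remains to show that each isomorphism class contains only countably many of the $M_S$. We regard all of them as subalgebras of $M_\N$. Suppose that there are isomorphisms $\theta_S\colon M_S\to M_{S_0}$ for uncountably many $S$. Since $L^2(M_{S_0})$ is separable, two of these sets $S\neq T$ satisfy $\|\theta_S(u_{s_i})-\theta_T(u_{s_i})\|_2<\delta$ for all $i$. By symmetry, we may assume that there is $j\in S\setminus T$. The isomorphism $\theta:=\theta_T^{-1}\circ\theta_S\colon M_S\to M_T$ satisfies $\|\theta(u_{s_i})-u_{s_i}\|_2<\delta$ for all $i$.

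Let $V=\ell^2_0([m_j])\subset L^\infty(X_S)$ and $C=L^\infty(X_T)$. The subgroup $\Sym_{m_j}\subset G$ acts trivially on $C$ and has no non-zero invariant vector in $V$. This contradicts Lemma \ref{rigid}. \qed

\subsection{\bf Proof of Theorem \ref{B}}

\noindent
\textit{Step 1: the algebra.} Put $Z_j:=\{(a,b)\in[m_j]^2\mid a\neq b\}$, with the uniform probability measure, and let $\bar Z_j$ be the set of unordered pairs. Decompose
\[
\ell^\infty(Z_j)=C_j^0\oplus C_j^1
\]
into symmetric and antisymmetric functions. This is an $\Sym_{m_j}$-invariant $\mathbb Z/2\mathbb Z$-grading, and $C^0_j=\ell^\infty(\bar Z_j)$. The function $h_j(a,b):=\operatorname{sign}(a-b)$ is a self-adjoint unitary with $C_j^1=h_jC_j^0$.

Take self-adjoint unitaries $p,q\in\mathbb M_2(\C)$ with $pq=-qp$, and define
\[
D_k:=\bigoplus_{\varepsilon,\eta\in\{0,1\}}C^\varepsilon_{2k-1}\otimes C^\eta_{2k}\otimes\C p^\varepsilon q^\eta
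\ \subset\ \ell^\infty(Z_{2k-1})\otimes\ell^\infty(Z_{2k})\otimes\mathbb M_2(\C).
\]
This is a unital $*$-subalgebra, and we give it the restriction of the product trace. It is invariant under $G$, which acts trivially on $\mathbb M_2(\C)$. The map $F\otimes F'\otimes p^\varepsilon q^\eta\mapsto F\otimes F'$ is a $G$-equivariant unitary from $L^2(D_k)$ onto $L^2(Z_{2k-1})\otimes L^2(Z_{2k})$. Hence the action on $B:=\overline{\bigotimes}_kD_k$ is admissible, with $H_j=\ell^2(Z_j)$. By Proposition \ref{main}, $M:=B\rtimes\Gamma$ is non-injective, satisfies (AO) and has both approximation properties.

Put
\[
\mathcal Z_k:=C^0_{2k-1}\otimes C^0_{2k}\otimes1,\qquad
x_k:=h_{2k-1}\otimes1\otimes p,\qquad
y_k:=1\otimes h_{2k}\otimes q.
\]
The elements $x_k$ and $y_k$ are anticommuting self-adjoint unitaries which commute with $\mathcal Z_k$. As a tracial algebra, $D_k=\mathcal Z_k\otimes C^*(x_k,y_k)\simeq\mathcal Z_k\otimes\mathbb M_2(\C)$. It follows that the center of $B$ is
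\[
\mathcal Z(B)=\overline{\bigotimes}_k\mathcal Z_k=L^\infty\Big(\prod_j\bar Z_j\Big).
\]
The action of $\Gamma$ on $\prod_j\bar Z_j$ is ergodic by Proposition \ref{main}. It is free by Lemma \ref{reps}(3) applied to $\ell^2(\bar Z_j)\ominus\C1$, as in the proof of Theorem \ref{A}. Therefore $\mathcal Z(B)'\cap M=B$, and $M$ is a $\rm II_1$ factor.

\medskip
\noindent
\textit{Step 2: the Cartan subalgebras.} For $S\subset\N$, put
\[
A_S:=\overline{\bigotimes}_kA_{S,k},\qquad
A_{S,k}:=\begin{cases}\mathcal Z_k+\mathcal Z_kx_k&(k\in S),\\ \mathcal Z_k+\mathcal Z_ky_k&(k\notin S).\end{cases}
\]
Each $A_{S,k}$ is maximal abelian in $D_k$, so $A_S$ is maximal abelian in $B$. Since $A_S$ contains $\mathcal Z(B)$, we have $A_S'\cap M=A_S'\cap B=A_S$.

The subspaces
\[
\mathcal Z_kx_k=C^1_{2k-1}\otimes C^0_{2k}\otimes\C p,\qquad
\mathcal Z_ky_k=C^0_{2k-1}\otimes C^1_{2k}\otimes\C q
\]
are $G$-invariant, and hence so is $A_S$. In particular all $u_g$ normalize $A_S$. So do all $x_k$, all $y_k$ and all unitaries of $\mathcal Z(B)$. These elements generate $M$, so $A_S$ is a Cartan subalgebra.

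\medskip
\noindent
\textit{Step 3: unitary conjugacy.} Conjugation by the unitary $(x_k+y_k)/\sqrt2$ exchanges $x_k$ and $y_k$, and it fixes $\mathcal Z_k$ and $D_l$ $(l\neq k)$ pointwise. If $S\triangle T$ is finite, the product of these unitaries over $k\in S\triangle T$ conjugates $A_S$ onto $A_T$.

If $S\triangle T$ is infinite, we may assume that $S\setminus T$ is infinite. Let $a,b\in D_1\otimes\cdots\otimes D_n$ and $g,h\in\Gamma$. For $k\in S\setminus T$ with $k>n$, we have
\[
(au_g)\,x_k\,(bu_h)=a\,\alpha_g(b)\,\alpha_g(x_k)\,u_{gh}.
\]
Here $a\alpha_g(b)\in D_1\otimes\cdots\otimes D_n$, while $\alpha_g(x_k)\in\mathcal Z_kx_k$ is orthogonal to $A_{T,k}$ in $L^2(D_k)$. Since $E_{A_T}=(\bigotimes_lE_{A_{T,l}})\circ E_B$, it annihilates this element. Thus the unitaries $x_k\in A_S$ $(k\in S\setminus T)$ show that $A_S\not\preceq A_T$. This proves (1).

\medskip
\noindent
\textit{Step 4: conjugacy by automorphisms.} We claim that if $S\not\subset T$ and $\theta\in\operatorname{Aut}(M)$ satisfies $\theta(A_S)=A_T$, then
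\begin{equation}\label{far}
\max_i\|\theta(u_{s_i})-u_{s_i}\|_2\geq\delta.
\end{equation}
Take $k\in S\setminus T$ and write $j=2k-1$ and $m=m_j$. Consider the $\Sym_m$-invariant space
\[
V_0:=\Big\{F\in C^1_j\ \Big|\ \sum_{b\neq a}F(a,b)=0\ \text{ for all }a\in[m]\Big\}.
\]
It is non-zero, since it contains the antisymmetric function given by an oriented triangle.

Let $F\in V_0$ be invariant under the stabilizer of the unordered pair $\{1,2\}$. By antisymmetry, $F(a,b)=0$ if $a$ and $b$ both lie in $\{1,2\}$ or both lie outside it. On the pairs $(a,b)$ with $a\in\{1,2\}$ and $b\notin\{1,2\}$, the function $F$ is constant. The constant is zero because $\sum_{b\neq1}F(1,b)=0$. So $F=0$. By Frobenius reciprocity, $V_0$ has no irreducible component in common with $\ell^2(\bar Z_j)$.

Now put $V:=V_0\otimes1\otimes p\subset A_{S,k}\subset A_S$. Since $k\notin T$, the restriction of $L^2(A_T)$ to $\Sym_{m_j}\subset G$ is a multiple of $C_j^0=\ell^2(\bar Z_j)$. Hence $V$ and $L^2(A_T)$ have no irreducible component in common. As $\theta(V)\subset A_T$, Lemma \ref{rigid} with $C=A_T$ gives \eqref{far}.

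Finally, fix $S_0$ and suppose that there are $\theta_S\in\operatorname{Aut}(M)$ with $\theta_S(A_S)=A_{S_0}$ for uncountably many $S$. By separability of $L^2(M)$, two of these sets $S\neq T$ satisfy $\|\theta_S(u_{s_i})-\theta_T(u_{s_i})\|_2<\delta$ for all $i$. We may assume that $S\not\subset T$. Then $\theta=\theta_T^{-1}\circ\theta_S$ maps $A_S$ onto $A_T$ and violates \eqref{far}. This proves (2). Solidity of $M$ follows from \cite{Oz04}. \qed

\section{\bf Relative commutants in tensor squares}

\subsection{\bf Proof of Theorem \ref{C}}

Let $V_j=\ell^2_0([m_j])$ be the standard irreducible representation of $\Sym_{m_j}$, and put $n_j:=\dim V_j=m_j-1$. Let $D_j:=\B(V_j)$, with the normalized trace $\operatorname{tr}$ and the adjoint action. The representation $L^2(D_j)\simeq V_j\otimes\overline{V_j}$ is contained in $\ell^2([m_j]^2)$, and its invariant vectors are the scalars. So the action on the hyperfinite $\rm II_1$ factor $R:=\overline{\bigotimes}_jD_j$ is admissible. By Proposition \ref{main}, $N:=R\rtimes\Gamma$ is non-injective, satisfies (AO) and has both approximation properties.

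We first show that the action is outer. If $\alpha_g$ is inner, then approximating the implementing unitary by elements of $D_1\otimes\cdots\otimes D_n$ gives
\[
\sup_{v\in\mathcal U(D_j)}\|\alpha_g(v)-v\|_2\to0\qquad(j\to\infty).
\]
On the other hand, for $g\neq e$, Lemma \ref{reps}(3) shows that
\[
\int_{\mathcal U(D_j)}\tau(\alpha_g(v)v^*)\,dv=|\operatorname{tr}(V_j(\sigma_j(g)))|^2\to0.
\]
Hence $\alpha_g$ is outer for every $g\neq e$. So $R'\cap N=\C$, the algebra $N$ is a $\rm II_1$ factor, and (1) holds.

For (2), take matrix units $(e^j_{ab})_{a,b}$ of $D_j$ and consider the flip
\[
w_j:=\sum_{a,b}e^j_{ab}\otimes e^j_{ba}\ \in\ D_j\otimes D_j\ \subset\ N\ovt N.
\]
The $w_j$ are commuting self-adjoint unitaries. Let $Q$ be the von Neumann algebra they generate. For $y\in N$ we have $(\id\otimes\tau)(w_j(1\otimes y))=n_j^{-1}E_{D_j}(y)$. Therefore, for $a,a',b,b'\in N$,
\[
\big\|E_{N\otimes1}\big((a\otimes a')w_j(b\otimes b')\big)\big\|_2
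=n_j^{-1}\|aE_{D_j}(b'a')b\|_2\to0.
\]
This gives $Q\not\preceq N\otimes1$. By symmetry, $Q\not\preceq1\otimes N$.

The flip commutes with $v\otimes v$ for every $v\in D_j$. Since $\alpha_g$ is inner on $D_j$, we get $(\alpha_g\otimes\alpha_g)(w_j)=w_j$, that is,
\[
u_g\otimes u_g\in Q'\cap(N\ovt N)\qquad(g\in\Gamma).
\]
Suppose that $Q'\cap(N\ovt N)$ is amenable relative to $1\otimes N$. Then the basic construction $\B(L^2(N))\ovt N$ has a state which is invariant under all $\Ad(u_g\otimes u_g)$. Let $\ell^\infty(\Gamma)$ act by multiplication on the second leg of $L^2(N)=L^2(R)\otimes\ell^2(\Gamma)$. On $\ell^\infty(\Gamma)\otimes1$, the automorphism $\Ad(u_g\otimes u_g)$ is left translation by $g$. So the state restricts to an invariant mean on $\Gamma$, which is impossible. The case of $N\otimes1$ is symmetric. \qed

\begin{thebibliography}{CGTV24}
\small

\bibitem[AO75]{AO75} C. A. Akemann and P. A. Ostrand, \textit{On a tensor product $C^*$-algebra associated with the free group on two generators}. J. Math. Soc. Japan \textbf{27} (1975), 589--599.

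\bibitem[BC19]{BC19} C. Bordenave and B. Collins, \textit{Eigenvalues of random lifts and polynomials of random permutation matrices}. Ann. of Math. \textbf{190} (2019), 811--875.

\bibitem[BIS17]{BIS17} R. Boutonnet, A. Ioana and A. Salehi Golsefidy, \textit{Local spectral gap in simple Lie groups and applications}. Invent. Math. \textbf{208} (2017), 715--802.

\bibitem[BO08]{BO} N. P. Brown and N. Ozawa, \textit{$C^*$-algebras and finite-dimensional approximations}. Graduate Studies in Mathematics 88, Amer. Math. Soc., 2008.

\bibitem[Ca24]{Ca24} E. Cassidy, \textit{Random permutations acting on $k$-tuples have near-optimal spectral gap and $k=\mathrm{poly}(n)$}. arXiv:2412.13941.

\bibitem[CGTV24]{CGTV} C.-F. Chen, J. Garza-Vargas, J. A. Tropp and R. van Handel, \textit{A new approach to strong convergence}. arXiv:2405.16026.

\bibitem[CS13]{CS13} I. Chifan and T. Sinclair, \textit{On the structural theory of $\rm II_1$ factors of negatively curved groups}. Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{46} (2013), 1--33.

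\bibitem[CSU13]{CSU13} I. Chifan, T. Sinclair and B. Udrea, \textit{On the structural theory of $\rm II_1$ factors of negatively curved groups, II. Actions by product groups}. Adv. Math. \textbf{245} (2013), 208--236.

\bibitem[Co80]{Co80} A. Connes, \textit{A factor of type $\rm II_1$ with countable fundamental group}. J. Operator Theory \textbf{4} (1980), 151--153.

\bibitem[CJ82]{CJ82} A. Connes and V. F. R. Jones, \textit{A $\rm II_1$ factor with two nonconjugate Cartan subalgebras}. Bull. Amer. Math. Soc. \textbf{6} (1982), 211--212.

\bibitem[DP23]{DP23} C. Ding and J. Peterson, \textit{Biexact von Neumann algebras}. arXiv:2309.10161.

\bibitem[Ha79]{Ha79} U. Haagerup, \textit{An example of a non nuclear $C^*$-algebra, which has the metric approximation property}. Invent. Math. \textbf{50} (1979), 279--293.

\bibitem[HT05]{HT05} U. Haagerup and S. Thorbj{\o}rnsen, \textit{A new application of random matrices: $\mathrm{Ext}(C^*_{\rm red}(F_2))$ is not a group}. Ann. of Math. \textbf{162} (2005), 711--775.

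\bibitem[HI17]{HI17} C. Houdayer and Y. Isono, \textit{Unique prime factorization and bicentralizer problem for a class of type $\rm III$ factors}. Adv. Math. \textbf{305} (2017), 402--455.

\bibitem[Is15]{Is15} Y. Isono, \textit{Examples of factors which have no Cartan subalgebras}. Trans. Amer. Math. Soc. \textbf{367} (2015), 7917--7937. arXiv:1209.1728.

\bibitem[Oz04a]{Oz04} N. Ozawa, \textit{Solid von Neumann algebras}. Acta Math. \textbf{192} (2004), 111--117.

\bibitem[Oz04b]{Oz04b} N. Ozawa, \textit{There is no separable universal $\rm II_1$-factor}. Proc. Amer. Math. Soc. \textbf{132} (2004), 487--490.

\bibitem[Oz09]{Oz09} N. Ozawa, \textit{An example of a solid von Neumann algebra}. Hokkaido Math. J. \textbf{38} (2009), 557--561.

\bibitem[OP04]{OP04} N. Ozawa and S. Popa, \textit{Some prime factorization results for type $\rm II_1$ factors}. Invent. Math. \textbf{156} (2004), 223--234.

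\bibitem[OP10a]{OP10} N. Ozawa and S. Popa, \textit{On a class of $\rm II_1$ factors with at most one Cartan subalgebra}. Ann. of Math. \textbf{172} (2010), 713--749.

\bibitem[OP10b]{OP10b} N. Ozawa and S. Popa, \textit{On a class of $\rm II_1$ factors with at most one Cartan subalgebra, II}. Amer. J. Math. \textbf{132} (2010), 841--866.

\bibitem[Po06]{Po06} S. Popa, \textit{Strong rigidity of $\rm II_1$ factors arising from malleable actions of w-rigid groups, I}. Invent. Math. \textbf{165} (2006), 369--408.

\bibitem[PV14]{PV14} S. Popa and S. Vaes, \textit{Unique Cartan decomposition for $\rm II_1$ factors arising from arbitrary actions of hyperbolic groups}. J. Reine Angew. Math. \textbf{694} (2014), 215--239.

\bibitem[Pow75]{Pow75} R. T. Powers, \textit{Simplicity of the $C^*$-algebra associated with the free group on two generators}. Duke Math. J. \textbf{42} (1975), 151--156.

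\bibitem[Sol26]{Sol26} \textit{Solid group von Neumann algebras beyond biexactness}. Preprint, arXiv:2612.15272.

\bibitem[SV12]{SV12} A. Speelman and S. Vaes, \textit{A class of $\rm II_1$ factors with many non conjugate Cartan subalgebras}. Adv. Math. \textbf{231} (2012), 2224--2251.

\end{thebibliography}

\end{document}
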